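\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\fq}{\mathfrak q}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\def\d{\partial}
\DeclareMathOperator{\RE}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of multi-solitons]{Uniqueness of multi-solitons in the mass-critical Schr\"odinger equation}
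\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing $L^2$-critical nonlinear Schr\"odinger equation in dimensions one, two and three. Given $K$ ground state solitary waves with distinct velocities, there is a solution which behaves like their sum for large time. Its uniqueness was known only under assumptions on the rate of convergence. We prove that it is unique among all $L^2$ solutions which converge to this sum in $L^2$, with no rate, no additional regularity and no spectral assumption. This follows from a rigidity property: a solution whose mass is at most $K$ times that of the ground state, and which stays close to $K$ separating solitons of scale comparable to one, is a multi-soliton. By a conformal transform, we also obtain the uniqueness of Merle's solutions blowing up at $K$ points.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

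\subsection{Basic setting}
We consider the focusing nonlinear Schr\"odinger equation (NLS) with mass-critical power,
\begin{equation}\label{eq:nls}
i\d_tu+\Delta u+|u|^{p-1}u=0,\quad x\in\R^d,\quad p=1+\frac4d,
\end{equation}
for $1\le d\le3$. When $d=2$, this is the usual model for the self-focusing of a laser beam; see e.g. \cite{SuSu}. We set $q=p+1$. Two formally conserved quantities will appear in the discussion:
\smallbreak

$\bullet$ Mass: $M(u)=\|u\|_{L^2}^2$,

$\bullet$ Energy: $E(u)=\frac12\|\nabla u\|_{L^2}^2-\frac1q\|u\|_{L^q}^q$.
\smallbreak

Only the first one is needed to solve the Cauchy problem \cite{CW89,Caz}.

\begin{proposition}[Local well-posedness]\label{prop:LWP}
For $u_0\in L^2(\R^d)$ and $t_0\in\R$, equation \eqref{eq:nls} has a unique maximal solution $u\in C(I;L^2)\cap L^q_{\loc}(I;L^q)$ with $u(t_0)=u_0$. Its mass is constant.
\end{proposition}

Throughout, the word \emph{solution} refers to this class. Let $Q$ be the ground state, that is, the unique \cite{Kwong} positive radial solution in $H^1(\R^d)$ of
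\[
\Delta Q-Q+Q^p=0.
\]
The sharp Gagliardo--Nirenberg inequality \cite{W83} can be written
\begin{equation}\label{eq:GN}
E(u)\ge\frac12\Big(1-\Big(\frac{M(u)}{M(Q)}\Big)^{2/d}\Big)\|\nabla u\|_{L^2}^2,\quad u\in H^1(\R^d).
\end{equation}

\begin{definition}\label{def:multi}
A \emph{solitary wave} with velocity $v\in\R^d$ is a solution of the form
\begin{equation}\label{eq:R}
R(t,x)=\frac1{\lambda^{d/2}}Q\Big(\frac{x-x_0-vt}{\lambda}\Big)
e^{i\left(\frac12v\cdot x-\frac14|v|^2t+\lambda^{-2}t+\vartheta\right)},
\end{equation}
with $\lambda>0$, $x_0\in\R^d$, $\vartheta\in\R$. Let $R_1,\dots,R_K$ be solitary waves with pairwise distinct velocities. A \emph{multi-soliton} associated with them is a solution $u$, defined for large time, such that
\begin{equation}\label{eq:multi}
\Big\|u(t)-\sum_{k=1}^KR_k(t)\Big\|_{L^2}\longrightarrow0\quad\text{as }t\to+\infty.
\end{equation}
\end{definition}

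\subsection{Multi-solitons}
The existence of such solutions goes back to Merle \cite{Merle90}. It was extended to other powers in \cite{MM06,CMM11}; see \cite{CF21} for a unified statement.

\begin{proposition}[Existence]\label{prop:exist}
For any solitary waves $R_1,\dots,R_K$ with pairwise distinct velocities, there is a multi-soliton $u\in C([t_0,\infty[;H^1)$ for which \eqref{eq:multi} holds in $H^1$, at an exponential rate.
\end{proposition}

Uniqueness is a different matter. For the subcritical and critical generalized Korteweg--de Vries equations, it was proved in the energy space by Martel \cite{Martel05}, by means of monotonicity formulas which have no counterpart for NLS. For mass-supercritical NLS it is false \cite{CLC11,Combet}. For critical and subcritical NLS it is a well-known open problem; see the survey \cite{MartelICM} and the introductions of \cite{CF21,CSZ23}.

The available results are conditional. C\^ote and Friederich \cite{CF21} proved uniqueness among the solutions which converge in $H^1$ at the rate $t^{-N}$, for some large $N$. For \eqref{eq:nls} with $d=1,2$, Cao, Su and Zhang \cite{CSZ23} lowered the rate to $t^{-2-}$ in $H^1$, and to $t^{-1/2-}$ in the conformal space $\Sigma=H^1\cap L^2(|x|^2dx)$. Our first result removes the rate, as well as the finiteness of the energy.

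\begin{theorem}[Uniqueness of multi-solitons]\label{theo:unique}
Let $1\le d\le3$, $K\ge1$, and let $R_1,\dots,R_K$ be solitary waves with pairwise distinct velocities. Any two solutions of \eqref{eq:nls} satisfying \eqref{eq:multi} coincide. In particular, a solution satisfying \eqref{eq:multi} is the one given by Proposition~\ref{prop:exist}.
\end{theorem}

\subsection{The threshold mass}
A multi-soliton has mass $KM(Q)$. Our second result shows that this value is a threshold. Below it, no solution remains close to $K$ separating solitons of scale comparable to one. At the threshold, only multi-solitons do so.

\begin{theorem}[Rigidity at the threshold mass]\label{theo:rigid}
Let $1\le d\le3$, $K\ge1$ and $b\ge1$. There exists $\alpha>0$ with the following property. Let $u$ be a solution of \eqref{eq:nls} on $[t_0,\infty[$ such that
\[
M(u)\le KM(Q).
\]
Assume that there are continuous functions $\theta_k^0,\lambda_k^0,z_k^0,\xi_k^0$ of $t$, $1\le k\le K$, with
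\[
\frac1b\le\lambda_k^0(t)\le b,\qquad\lim_{t\to\infty}\frac{|z_j^0(t)-z_k^0(t)|}{\log t}=\infty\quad(j\ne k),
\]
such that for all $t\ge t_0$,
\begin{equation}\label{eq:close}
\Big\|u(t)-\sum_{k=1}^K\frac{e^{i\theta_k^0+i\xi_k^0\cdot(x-z_k^0)}}{(\lambda_k^0)^{d/2}}Q\Big(\frac{x-z_k^0}{\lambda_k^0}\Big)\Big\|_{L^2}\le\alpha.
\end{equation}
Then $M(u)=KM(Q)$, and there are solitary waves $R_1,\dots,R_K$, with pairwise distinct velocities, such that
\begin{equation}\label{eq:rate}
\Big\|u(t)-\sum_{k=1}^KR_k(t)\Big\|_{L^2}=O(t^{-7}).
\end{equation}
\end{theorem}

For $K=1$, this is contained in Dodson's classification of the non-scattering solutions of mass $M(Q)$ \cite{Dod1,Dod2}. The bound on the mass cannot be dropped. Indeed, for $d=1,2$, the conformal images of the solutions of Bourgain and Wang \cite{BW} consist of one soliton and of a small, nonzero, dispersive part.
\smallbreak

Our starting point is the argument by which Carles and Sparber \cite{CS} prove scattering at the mass $M(Q)$ for the two-dimensional cubic-quintic equation (see \cite{YZL} for the extension to all $H^1$ data of this mass). At that mass, \eqref{eq:GN} gives a sign to the critical part of the virial and pseudo-conformal identities. The defocusing perturbation is therefore controlled a priori, and this control is incompatible with a solution that keeps the shape of $Q$. The use of \eqref{eq:GN} together with truncated virials originates in \cite{Merle93,Banica}.

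Equation \eqref{eq:nls} contains no perturbation, but at the mass $KM(Q)$ the radiation plays the same role. Here is the formal reason. Let $M_k$ and $E_k$ be the mass and the energy near the $k$-th soliton, in its rest frame, and let $\lambda_k$ be its scale. To first order, \eqref{eq:GN} reads $2\lambda_k^2E_k\ge M(Q)-M_k$. A single $E_k$ has no sign, since the solitons may exchange mass. However,
\[
2\sum_{k=1}^K\lambda_k^2E_k\ge KM(Q)-\sum_{k=1}^KM_k\ge M(u)-\sum_{k=1}^KM_k,
\]
and the right hand side is the mass located away from the solitons. By the virial identity, $E_k$ is proportional to the second derivative of $\lambda_k^2$. We thus expect $\sum_k\lambda_k^4$ to be convex, with a second derivative that dominates the squared norm of the remainder $w$. Since the scales are bounded, this should give
\begin{equation}\label{eq:heur1}
\int^\infty t\,\|w(t)\|_{L^2}^2\,dt<\infty.
\end{equation}
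We make this rigorous with a virial which is truncated in both space and frequency. For $K=1$, a frequency-truncated Morawetz estimate serves a similar purpose in \cite{Dod1,Dod2}.

The decay \eqref{eq:heur1} is too weak for the energy method. The linearized energies of two solitons differ in the region between them, and gluing them produces errors of size $\|w\|_{H^1}^2/t$, with a constant which is not small. We use instead a conserved form of the linearized flow which equals the $L^2$ norm up to a localized term. It is the same in all frames away from the solitons, so nothing has to be glued. Up to negligible terms, it gives
\begin{equation}\label{eq:heur2}
\|w(t)\|_{L^2}^2\lesssim\int_t^\infty\|w(t')\|_{L^2}^3\,dt'.
\end{equation}
A nontrivial solution of \eqref{eq:heur2} cannot decay faster than $1/t$, and this rate is just excluded by \eqref{eq:heur1}.

\begin{remark}
We use no information on internal modes, resonances or embedded eigenvalues of the linearized operator. The assumption $d\le3$ ensures $p>2$, which we need for the cubic power in \eqref{eq:heur2}. Higher dimensions and mass-subcritical powers are not covered.
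\end{remark}

\subsection{Finite time blow-up}
The conformal transform
\begin{equation}\label{eq:conf}
\psi(\tau,x)=\frac1{|\tau|^{d/2}}e^{i|x|^2/(4\tau)}u\Big(\frac{-1}\tau,\frac x{|\tau|}\Big),\quad\tau<0,
\end{equation}
is an isometry of $L^2$ at each time. It maps the solutions defined near $t=+\infty$ onto the solutions defined near $\tau=0^-$; see \cite{Caz}. The image of the solitary wave \eqref{eq:R} with $x_0=0$ and parameters $(\lambda_k,v_k,\vartheta_k)$ is
\[
S_k(\tau,x)=\frac1{(\lambda_k|\tau|)^{d/2}}Q\Big(\frac{x-v_k}{\lambda_k|\tau|}\Big)
e^{i\left(\frac{|x-v_k|^2}{4\tau}-\frac1{\lambda_k^2\tau}+\vartheta_k\right)},
\]
which blows up at the point $v_k$. Proposition~\ref{prop:exist} and Theorem~\ref{theo:unique} therefore imply:

\begin{corollary}[Uniqueness of $K$-point blow-up]
Let $1\le d\le3$, let $v_1,\dots,v_K$ be distinct points, and let $\lambda_k>0$, $\vartheta_k\in\R$. There is exactly one solution $\psi$ of \eqref{eq:nls}, defined near $\tau=0^-$, such that
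\[
\Big\|\psi(\tau)-\sum_{k=1}^KS_k(\tau)\Big\|_{L^2}\longrightarrow0\quad\text{as }\tau\to0^-.
\]
\end{corollary}

This is the solution constructed in \cite{Merle90}. Its uniqueness was proved in \cite{CSZ23} for $d=1,2$, among finite energy solutions with a convergence rate $|\tau|^{0+}$.
\smallbreak

In Section~\ref{sec:linear}, we construct the two quadratic forms described above. Section~\ref{sec:rigid} contains the proof of Theorem~\ref{theo:rigid}, and Section~\ref{sec:unique} that of Theorem~\ref{theo:unique}.

\section{Properties of the linearized flow}\label{sec:linear}

\subsection{Spectral properties}
We view $L^2(\R^d;\C)$ as a real Hilbert space, with $\ip fg=\RE\int f\bar g$ and norm $\|\cdot\|$. All operators are $\R$-linear. Let $F(z)=|z|^{p-1}z$. For $w=w_1+iw_2$, we write
\[
F(Q+w)=F(Q)+Vw+N(w),\qquad Vw=Q^{p-1}(pw_1+iw_2),
\]
and we set
\[
L=1-\Delta-V,\quad A=-iL,\quad\Lambda=\frac d2+y\cdot\nabla,\quad W=V+\frac12\,y\cdot\nabla V.
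\]
The operators $V$, $W$, $L$ are symmetric, and $\Lambda$ is antisymmetric. The linearization of \eqref{eq:nls} at $e^{is}Q$ is $\d_sw=Aw$.

We recall some classical facts from \cite{W85,Kwong}; see also \cite{CGNT,RS11}. We have $|\nabla Q|\lesssim Q\lesssim e^{-|y|}$. There is a real radial function $\rho$ such that
\begin{equation}\label{eq:algebra}
\begin{aligned}
&L(iQ)=0,&&L\Lambda Q=-2Q,&&L(i|y|^2Q)=-4i\Lambda Q,\\
&L\rho=|y|^2Q,&&L\d_jQ=0,&&L(iy_jQ)=-2i\d_jQ.
\end{aligned}
\end{equation}
The elements of the real vector space
\[
\cG=\operatorname{span}\{iQ,\ \Lambda Q,\ i|y|^2Q,\ \rho,\ \d_jQ,\ iy_jQ\ ;\ 1\le j\le d\}
\]
are smooth, and they are $O(e^{-|y|/2})$ together with their derivatives. By \eqref{eq:algebra}, $A\cG\subset\cG$ and $A^4=0$ on $\cG$. With $\kappa=\frac14\|yQ\|^2$, we have
\begin{equation}\label{eq:pairing}
\begin{aligned}
&\ip{\Lambda Q}Q=0,&&\ip{\Lambda Q}{|y|^2Q}=-4\kappa,\\
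&\ip\rho Q=2\kappa,&&\ip{\d_jQ}{y_lQ}=-\tfrac12\delta_{jl}M(Q).
\end{aligned}
\end{equation}
Let
\[
\cO=\{|y|^2Q,\ y_jQ,\ i\rho,\ i\Lambda Q,\ i\d_jQ\ ;\ 1\le j\le d\},\qquad
\ell(f)=\big(\ip f\psi\big)_{\psi\in\{Q\}\cup\cO}.
\]
The family $\{Q\}\cup\cO$ is a basis of $i\cG$. There exists $0<\mu\le1$ such that
\begin{equation}\label{eq:coer}
\ip{Lf}f\ge\mu\|f\|_{H^1}^2-\mu^{-1}|\ell(f)|^2,\quad f\in H^1(\R^d).
\end{equation}
This is the nondegenerate, second order version of \eqref{eq:GN}, and it is our only spectral input.

Let $X=\ker\ell$. By \eqref{eq:pairing} and parity, $\ell$ is an isomorphism from $\cG$ onto $\R^{2d+4}$, so $L^2=\cG\oplus X$. We denote by $\Pi$ the projection onto $X$ along $\cG$. Since $A^*(i\psi)=-iA\psi$, we have
\begin{equation}\label{eq:nilp}
\ell(Af)=\mathsf n\,\ell(f),\quad\text{for a matrix $\mathsf n$ with }\mathsf n^4=0.
\end{equation}
In particular, $\Pi$ commutes with $A$ on $H^2$.

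\begin{definition}
Let $\|f\|_{\loc}=\|e^{-|y|/4}f\|$. A symmetric operator $\sT$ on $L^2$ is \emph{localized} if
\[
\|e^{|y|/4}\sT f\|_{H^1}\lesssim\|f\|_{\loc}.
\]
It is \emph{admissible} if, in addition, the quadratic form $\dot\sT(f)=2\ip{Af}{\sT f}$, defined on $H^2$, satisfies $|\dot\sT(f)|\lesssim\|f\|_{\loc}^2$. We then extend $\dot\sT$ to $L^2$ by continuity.
\end{definition}

\begin{lemma}\label{lem:chain}
Let $\sT$ be admissible, and let $\lambda$ be a positive continuous function on an interval $I$. Suppose that $w\in C(I;L^2)$ solves $\d_tw=\lambda^{-2}Aw+\Phi$, with $(1+|y|^2)^{-1}\Phi\in L^1_{\loc}(I;H^{-1})$. Then $\ip{\sT w}w$ is locally absolutely continuous, and
\[
\frac d{dt}\ip{\sT w}w=\lambda^{-2}\dot\sT(w)+2\ip\Phi{\sT w}.
\]
\end{lemma}

\begin{proof}
Let $J_\epsilon$ be the convolution with a compactly supported mollifier. The formula holds for $J_\epsilon w\in C(I;H^2)$, with the source term $J_\epsilon\Phi+i\lambda^{-2}[J_\epsilon,V]w$. This term converges to $\Phi$ in the weighted space of the statement, and $e^{|y|/4}\sT J_\epsilon w$ converges to $e^{|y|/4}\sT w$ in $H^1$, locally uniformly in time. We may thus pass to the limit in the integrated identity.
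\end{proof}

\subsection{A truncated virial}
For smooth and decaying $g$, integration by parts gives
\begin{equation}\label{eq:linvirial}
\|g\|^2-\ip{Wg}g+\ip{Lg}{\Lambda g}=\ip{Lg}g.
\end{equation}
The term $\ip{Lg}{\Lambda g}$ is the derivative of $\frac12\ip{ig}{\Lambda g}$ along the linearized flow. We need a version of \eqref{eq:linvirial} which makes sense in $L^2$. Smoothing the unknown before applying a virial identity is a known device; see e.g. \cite{KMM}.

\begin{proposition}[Virial estimate]\label{prop:B}
There exist an admissible operator $\sB$ and $c,C>0$ such that
\[
\|f\|^2-\ip{Wf}f+\dot\sB(f)\ge c\|f\|^2-C|\ell(f)|^2,\quad f\in L^2.
\]
\end{proposition}

\begin{proof}
Let $h,\eta\in]0,1[$, to be chosen in this order, and let $P=(1-h^2\Delta)^{-1/2}$. Take $\chi\in C_c^\infty(\R^d;[0,1])$ such that
\[
\chi(y)=1\ \text{ for }|y|\le1/\eta,\qquad(1+|y|)(|\nabla\chi|+|\Delta\chi|)\le\eta.
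\]
For instance, $\chi=\chi_0(\log(1+|y|^2)/T)$ works, where $\chi_0$ is a fixed cut-off and $T$ is large. We set
\[
\sB=-\tfrac12\,\chi P\,i\Lambda\,P\chi.
\]
The operators $P$ and $[y_j,P]$ map $L^2$ to $H^1$, and $\chi$ has compact support. Hence $\sB$ is localized.

Let $f\in H^2$ and $g=P\chi f$. By Plancherel's formula,
\begin{equation}\label{eq:fg}
\|\chi f\|^2=\|g\|^2+h^2\|\nabla g\|^2\le\|f\|^2,\qquad\|\chi f-g\|\le h\|\nabla g\|.
\end{equation}
Since $iA=L$, we have
\[
\dot\sB(f)=\ip{P\chi Lf}{\Lambda g}
=\ip{Lg}{\Lambda g}-\ip{[P,V]\chi f}{\Lambda g}+\ip{P[\Delta,\chi]f}{\Lambda g},
\]
with $\ip{Lg}{\Lambda g}=\|\nabla g\|^2+\frac12\ip{(y\cdot\nabla V)g}g$.

The kernel of $P$ is $h^{-d}k(\cdot/h)$, where $k\ge0$ is a Bessel kernel, all of whose moments are finite. Moreover,
\[
(1+|y|)\,|V(y)-V(y')|\lesssim|y-y'|\,(1+|y-y'|).
\]
Young's inequality gives $\|(1+|y|)[P,V]\chi f\|\lesssim h\|\chi f\|$. By \eqref{eq:fg},
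\[
|\ip{[P,V]\chi f}{\Lambda g}|\le Ch\|g\|_{H^1}^2.
\]
Next, $[\Delta,\chi]f=2\operatorname{div}(f\nabla\chi)-f\Delta\chi$. The symbols of $P$ and $P\nabla$ are bounded together with their gradients, so these operators are bounded on $L^2((1+|y|)^2dy)$. Hence
\[
|\ip{P[\Delta,\chi]f}{\Lambda g}|\le C_h\eta\|f\|^2,
\]
where $C_h$ depends on $h$ but not on $\eta$. These bounds involve only the values of $f$ on the support of $\chi$, so $\sB$ is admissible.

By \eqref{eq:fg} and the decay of $W$ and of the elements of $\cG$,
\begin{align*}
|\ip{Wf}f-\ip{Wg}g|&\lesssim h\|g\|_{H^1}^2+\eta\|f\|^2,\\
|\ell(f)-\ell(g)|&\lesssim h\|g\|_{H^1}+\eta\|f\|.
\end{align*}
Using \eqref{eq:linvirial} and \eqref{eq:coer}, we obtain
\[
\|g\|^2-\ip{Wf}f+\dot\sB(f)\ge(\mu-Ch)\|g\|_{H^1}^2-C_h\eta\|f\|^2-C|\ell(f)|^2.
\]
Fix $h$ such that $Ch\le\mu/2$, then $\eta$ such that $C_h\eta\le\mu/4$. Adding the inequality $\|f\|^2-\|g\|^2\ge\frac\mu2(\|f\|^2-\|g\|^2)$, we get the result with $c=\mu/4$. It extends to $L^2$ by density.
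\end{proof}

\subsection{A conserved form at the level of the mass}
The $L^2$ norm is not conserved by the linearized flow, since $\ip{Af}f=\ip{iVf}f$. We now correct it by a localized term. The resulting form is the number of quasi-particles of Bogoliubov's theory. The fact that the sign of the linearized operator differs from its free counterpart by a localized operator goes back to Buslaev and Perelman \cite{BP}. We give a construction which relies only on \eqref{eq:coer}.

\begin{proposition}[Modified mass]\label{prop:S}
There exist an admissible operator $\sS$ and $c,C>0$ such that:
\begin{enumerate}
\item $(1+\sS)\psi=0$ for all $\psi\in\cG$.
\item $\|f\|^2+\ip{\sS f}f\ge c\|f\|^2-C|\ell(f)|^2$ for all $f\in L^2$.
\item $\dot\sS(f)=-2\ip{iVf}f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let
\[
\tilde L=\Pi^*L\Pi+(1-\Pi)^*(1-\Pi)=:1-\Delta-\tilde V.
\]
By \eqref{eq:coer}, $\ip{\tilde Lf}f\approx\|f\|_{H^1}^2$ on the whole of $H^1$. The operator $\tilde V-V$ has finite rank, and its kernel is built from elements of $\cG+i\cG$. Hence
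\begin{equation}\label{eq:Vtilde}
\|e^{|y|/4}\tilde Vf\|\lesssim\|f\|_{\loc}.
\end{equation}
If $g\in X\cap H^2$ and $\psi\in\cG$, then $\ip{Lg}\psi=\ip g{iA\psi}=0$. Thus $\Pi^*Lg=Lg$, that is, $\tilde L=L$ on $X\cap H^2$.

For $\sigma\in\R$, we have $\ip{i\sigma f}f=0$. By the Lax--Milgram lemma, the operators
\[
T_\sigma=(\tilde L+i\sigma)^{-1},\qquad T^0_\sigma=(1-\Delta+i\sigma)^{-1}
\]
are bounded from $H^{-1}$ to $H^1$, uniformly in $\sigma$. They satisfy $T_\sigma^*=T_{-\sigma}$ and
\begin{equation}\label{eq:resolvent}
T_\sigma-T_\sigma^0=T^0_\sigma\tilde VT_\sigma=T_\sigma\tilde VT^0_\sigma=T^0_\sigma(\tilde V+\tilde VT_\sigma\tilde V)T^0_\sigma.
\end{equation}
Let $\varphi=\pm|y|/4$ and $U=e^\varphi T^0_\sigma g$. Multiply the equation for $T_\sigma^0g$ by $e^\varphi\bar U$ and integrate (truncating $\varphi$ first). The real and imaginary parts give
\[
\|U\|_{H^1}^2+|\sigma|\,\|U\|^2\lesssim\|e^\varphi g\|\,\|U\|.
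\]
Hence $\|U\|\lesssim(1+|\sigma|)^{-1}\|e^\varphi g\|$ and $\|U\|_{H^1}\lesssim(1+|\sigma|)^{-1/2}\|e^\varphi g\|$. With \eqref{eq:Vtilde} and the last expression in \eqref{eq:resolvent}, we infer
\[
\|e^{|y|/4}(T_\sigma-T^0_\sigma)g\|_{H^1}\lesssim(1+|\sigma|)^{-3/2}\|g\|_{\loc}.
\]
Therefore
\[
\tilde\sS=-\frac1\pi\int_\R i\,(T_\sigma-T_\sigma^0)\,i\,d\sigma
\]
is a localized operator. Since $\frac1\pi\int_0^\infty\frac{2r}{r^2+\sigma^2}d\sigma=1$ for $r>0$, Plancherel's formula yields
\begin{equation}\label{eq:formN}
\ip{(1+\tilde\sS)f}g=\frac1\pi\int_0^\infty\ip{(T_\sigma+T_{-\sigma})(if)}{ig}\,d\sigma.
\end{equation}

The first two identities in \eqref{eq:resolvent} show that $\|T_\sigma g\|_{H^1}\approx\|T^0_\sigma g\|_{H^1}$, uniformly in $\sigma$. Consequently,
\[
\ip{T_\sigma g}g=\ip{\tilde LT_\sigma g}{T_\sigma g}\approx\|T^0_\sigma g\|_{H^1}^2=\ip{T^0_\sigma g}g,
\]
and \eqref{eq:formN} gives $\ip{(1+\tilde\sS)f}f\approx\|f\|^2$.

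Define $\sS$ by $1+\sS=\Pi^*(1+\tilde\sS)\Pi$. Then $\sS$ is localized and (1) holds. Item (2) follows from $\|f\|\lesssim\|\Pi f\|+|\ell(f)|$.

To prove (3), let $f\in H^2$ and $g=\Pi f$. Then $i\Pi Af=Lg=\tilde Lg$. Since $T_{\pm\sigma}\tilde Lg=g\mp\sigma T_{\pm\sigma}(ig)$, we have
\[
\ip{(T_\sigma+T_{-\sigma})\tilde Lg}{ig}=2\ip g{ig}-\sigma\ip{(T_\sigma-T_\sigma^*)(ig)}{ig}=0.
\]
By \eqref{eq:formN}, $\ip{(1+\sS)Af}f=0$. Hence $\dot\sS(f)=-2\ip{Af}f=-2\ip{iVf}f$, and $\sS$ is admissible.
\end{proof}

\subsection{Several solitons}
For $\Gamma=(\theta,\lambda,z,\xi,\beta)\in\R\times]0,\infty[\times\R^d\times\R^d\times\R$, let
\[
G_\Gamma f(x)=\lambda^{-d/2}e^{i\theta+i\xi\cdot(x-z)+i\beta|y|^2/4}f(y),\qquad y=\frac{x-z}\lambda.
\]
These operators form a group of isometries of $L^2$. In the next lemma, $\fq$ is one of the two forms
\begin{equation}\label{eq:forms}
\fq_1(f)=\dot\sB(f)-\ip{Wf}f,\qquad\fq_2(f)=\ip{\sS f}f.
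\end{equation}
Both satisfy $|\fq(f)|\lesssim\|f\|_{\loc}^2$.

\begin{lemma}\label{lem:sum}
Let $G_k=G_{\Gamma_k}$, $1\le k\le K$, with $\lambda_k\le2b$ and $|z_j-z_k|\ge D$ for $j\ne k$. If $D$ is large enough, depending on $K$ and $b$, then
\[
\|g\|^2+\sum_k\fq(G_k^{-1}g)\ge c\|g\|^2-C\sum_k|\ell(G_k^{-1}g)|^2,\quad g\in L^2.
\]
\end{lemma}

\begin{proof}
Let $g_k$ be the product of $g$ with the indicator function of the ball $|x-z_k|<D/2$. These balls are disjoint. We apply Proposition~\ref{prop:B} or \ref{prop:S}, with $c\le1$, to each $G_k^{-1}g_k$, and we add $\|g-\sum_kg_k\|^2$. Since $\|G_k^{-1}(g-g_k)\|_{\loc}\le e^{-D/(16b)}\|g\|$, replacing $g_k$ by $g$ in $\fq$ and $\ell$ produces errors which are absorbed by $\frac c2\|g\|^2$.
\end{proof}

\section{Rigidity at the threshold mass}\label{sec:rigid}

In this section, $u$ satisfies the assumptions of Theorem~\ref{theo:rigid}. Implicit constants depend only on $d,K,b$, until Step~3 of Section~\ref{sec:proof}, where they may start to depend on $u$. We take $\alpha$ small in terms of $d,K,b$, and we work on $[t_1,\infty[$, with $t_1$ large depending also on $u$ and $\alpha$.

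A quantity is called \emph{negligible} if it is $O(e^{-\delta D(t)})$ for some $\delta>0$, where $D=\min_{j\ne k}|z_j^0-z_k^0|$. Since $D(t)/\log t\to\infty$, we may assume that each of the finitely many negligible quantities below is at most $t^{-20}$. They are all absent if $K=1$.

\subsection{Modulation}
As in \cite{MR05,RS11}, we include the conformal parameter $\beta$ in the decomposition. Let $\Gamma(t)$ be locally absolutely continuous, and write $\d_s=\lambda^2\d_t$. A direct computation shows that for $U(t)=G_{\Gamma(t)}f(t)$,
\begin{equation}\label{eq:conj}
\lambda^2G_\Gamma^{-1}\big(\d_tU-i\Delta U-iF(U)\big)=\d_sf-i\big(\Delta f-f+F(f)\big)-\cM f,
\end{equation}
where $\cM$ is the antisymmetric operator
\[
\cM=m_1\Lambda+m_2\cdot\nabla-im_3-im_4\cdot y-\tfrac i4m_5|y|^2,
\]
with
\begin{equation}\label{eq:m}
\begin{aligned}
&m_1=\frac{\lambda_s}\lambda-\beta,\qquad m_2=\frac{z_s}\lambda-2\lambda\xi,\qquad m_3=\theta_s-\xi\cdot z_s+\lambda^2|\xi|^2-1,\\
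&m_4=\lambda\xi_s-\frac\beta2m_2,\qquad m_5=\beta_s-\beta^2-2\beta m_1.
\end{aligned}
\end{equation}
Note that $\cM Q\in\cG$. By \eqref{eq:pairing} and parity,
\begin{equation}\label{eq:MQ}
\ip{\cM Q}{|y|^2Q}=-4\kappa m_1,\qquad\ip{\cM Q}{i\Lambda Q}=\kappa m_5,
\end{equation}
and the linear map $m\mapsto(\ip{\cM Q}\psi)_{\psi\in\cO}$ is invertible on $\R^{2d+3}$.

Let $G_k^0(t)$ be the operator with parameters $(\theta_k^0,\lambda_k^0,z_k^0,\xi_k^0,0)$.

\begin{lemma}[Decomposition]\label{lem:decomp}
There are locally absolutely continuous parameters $\Gamma_k(t)$, $t\ge t_1$, with the following properties. Set $G_k=G_{\Gamma_k}$ and
\[
w=u-\sum_kG_kQ,\qquad w_k=G_k^{-1}u-Q.
\]
Then $\ip{w_k}\psi=0$ for all $\psi\in\cO$, and
\[
\|w\|+|\beta_k|+|z_k-z_k^0|\lesssim\alpha,\qquad\frac1{2b}\le\lambda_k\le2b.
\]
If the left hand side of \eqref{eq:close} tends to zero, then so does $\|G_kQ-G_k^0Q\|$.
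\end{lemma}

\begin{proof}
Consider the equations $\ip f{G_\Gamma\psi}=\ip Q\psi$, $\psi\in\cO$, for $\|f-Q\|_{\loc}$ small and $\Gamma$ close to $\Gamma_*=(0,1,0,0,0)$. Up to signs, the differential in $\Gamma$ at $(Q,\Gamma_*)$ is the invertible map mentioned above. The implicit function theorem gives a $C^1$ solution $\Gamma(f)$, with $|\Gamma(f)-\Gamma_*|\lesssim\|f-Q\|_{\loc}$.

We apply this to $f=(G_k^0)^{-1}u(t)$. Then $\|f-Q\|_{\loc}$ is bounded by the left hand side of \eqref{eq:close} plus a negligible term. Setting $G_k=G_k^0G_{\Gamma(f)}$, we obtain continuous parameters with the required bounds.

Finally, $u$ is locally absolutely continuous with values in $H^{-2}$. Near any given time, the implicit function theorem, applied to the same equations, shows that $\Gamma_k(t)$ is a smooth function of $u(t)\in H^{-2}$. Hence $\Gamma_k$ is locally absolutely continuous.
\end{proof}

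The function $w_k$ contains the other solitons, but $w_k-G_k^{-1}w$ is negligible in every $L^r$ norm with an exponentially decaying weight. We set
\[
a_k=\ip{w_k}Q,\qquad n=\|w\|+t^{-10},\qquad\nu=n+\|w\|_{L^q},
\]
and
\[
\nu_2=\nu^2+\nu^p,\qquad\nu_3=\nu\,\nu_2=\nu^3+\nu^q.
\]
Thus $n\lesssim\alpha$, $|\ell(w_k)|=|a_k|\lesssim n$, and for fixed $\delta>0$,
\begin{equation}\label{eq:wk}
\|e^{-\delta|y|}w_k\|\lesssim n,\qquad\|e^{-\delta|y|}w_k\|_{L^r}\lesssim\nu,\quad2\le r\le q.
\end{equation}
Expanding the mass of $u$, we find
\begin{equation}\label{eq:mass}
-2\sum_ka_k=KM(Q)-M(u)+\|w\|^2+O(t^{-20}).
\end{equation}
Lemma~\ref{lem:sum}, applied to $w$, gives for both forms in \eqref{eq:forms},
\begin{equation}\label{eq:coerK}
\|w\|^2+\sum_k\fq(w_k)\ge cn^2-C\sum_ka_k^2-Ct^{-20}.
\end{equation}

In the next lemma, $k$ is fixed, and we drop this index from $a_k$, $\Gamma_k$, $m$, $\cM$ and $s$.

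\begin{lemma}[Modulation equations]\label{lem:mod}
For almost every $t\ge t_1$,
\begin{align}
|m|&\lesssim|a|+\nu_2,\qquad|m_1|+|a_s|\lesssim\nu_2,\label{eq:mod1}\\
\kappa m_5&=-2a-\ip{Ww_k}{w_k}+O(n|a|+\nu_3),\label{eq:mod2}\\
\d_s\ip{\sB w_k}{w_k}&=\dot\sB(w_k)+O(n|a|+\nu_3),\label{eq:mod3}\\
\d_s\big(2a-\ip{\sS w_k}{w_k}\big)&=O(\nu_3).\label{eq:mod4}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:conj},
\begin{equation}\label{eq:eqw}
\d_sw_k=Aw_k+iN(w_k)+\cM Q+\cM w_k.
\end{equation}
The quadratic part of $N(f)$, for $f=f_1+if_2$, is
\[
N_2(f)=\frac{p-1}2Q^{p-2}\big(pf_1^2+f_2^2+2if_1f_2\big).
\]
Since $(p-1)Q^{p-2}\Lambda Q=2Q^{p-1}+y\cdot\nabla Q^{p-1}$, we have
\begin{equation}\label{eq:N2}
\ip{N_2(f)}{\Lambda Q}=\ip{Wf}f,\qquad\ip{iN_2(f)}Q=-\ip{iVf}f.
\end{equation}
If $|f|\le Q/2$, Taylor's formula gives $|N|\lesssim Q^{p-2}|f|^2$ and $|N-N_2|\lesssim Q^{p-3}|f|^3$. Otherwise, $|N|+|N_2|\lesssim|f|^p$. As $p\ge7/3$, in all cases
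\[
|N(f)|\lesssim|f|^2+|f|^p,\qquad Q\,|N(f)-N_2(f)|\lesssim Q^{1/3}(|f|^3+|f|^q).
\]
Together with \eqref{eq:wk}, this yields
\begin{equation}\label{eq:Nbounds}
\begin{aligned}
&\|e^{-|y|/4}N(w_k)\|_{L^{q/p}}\lesssim\nu_2,\\
&\int(1+|y|)\,Q\,|N(w_k)-N_2(w_k)|\,dy\lesssim\nu_3.
\end{aligned}
\end{equation}

We take the scalar product of \eqref{eq:eqw} with $\psi\in\cO$. By \eqref{eq:algebra} and the orthogonality conditions, $\ip{Aw_k}\psi=\ip{w_k}{L(i\psi)}$ vanishes, except for $\psi=i\Lambda Q$, where it equals $2a$. Hence
\[
\ip{\cM Q}\psi=-\ip{Aw_k}\psi-\ip{iN(w_k)}\psi+O(n|m|).
\]
Since $n$ is small, this gives $|m|\lesssim|a|+\nu_2$. The choice $\psi=|y|^2Q$ and \eqref{eq:MQ} give $|m_1|\lesssim\nu_2$. The choice $\psi=i\Lambda Q$, with \eqref{eq:N2} and \eqref{eq:Nbounds}, gives \eqref{eq:mod2}.

Next, we take the scalar product of \eqref{eq:eqw} with $Q$. Since $L(iQ)=0$ and $\cM$ is antisymmetric,
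\begin{equation}\label{eq:as}
a_s=\ip{iN(w_k)}Q-\ip{w_k}{\cM Q}.
\end{equation}
This is $O(\nu_2)$, which completes the proof of \eqref{eq:mod1}.

Let $\sT$ be admissible. The exponent $q/p$ is conjugate to $q$, and $H^1\hookrightarrow L^q$. By \eqref{eq:Nbounds}, $|\ip{iN(w_k)}{\sT w_k}|\lesssim n\nu_2$. Also,
\[
|\ip{\cM w_k}{\sT w_k}|=|\ip{w_k}{\cM\sT w_k}|\lesssim|m|n^2\lesssim\nu_3.
\]
Lemma~\ref{lem:chain} thus gives
\[
\d_s\ip{\sT w_k}{w_k}=\dot\sT(w_k)+2\ip{\cM Q}{\sT w_k}+O(\nu_3).
\]
For $\sT=\sB$, this and \eqref{eq:mod1} imply \eqref{eq:mod3}. For $\sT=\sS$, items (1) and (3) of Proposition~\ref{prop:S} turn the right hand side into
\[
-2\ip{iVw_k}{w_k}-2\ip{\cM Q}{w_k}+O(\nu_3).
\]
By \eqref{eq:as}, \eqref{eq:N2} and \eqref{eq:Nbounds}, $2a_s$ has the same expansion. This proves \eqref{eq:mod4}.
\end{proof}

\subsection{Space-time norms}
We use the Strichartz estimate \cite{Caz}: if $\d_tf-i\Delta f=\Phi_1+\Phi_2$ on $J$ and $t'\in J$, then
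\begin{equation}\label{eq:strich}
\|f\|_{S(J)}\lesssim\|f(t')\|+\|\Phi_1\|_{L^1(J;L^2)}+\|\Phi_2\|_{L^{q/p}(J\times\R^d)},
\end{equation}
where $\|f\|_{S(J)}=\|f\|_{L^\infty(J;L^2)}+\|f\|_{L^q(J\times\R^d)}$. It shows that $\nu$ and $n$ are comparable on average.

\begin{lemma}\label{lem:strich}
If $J\subset[t_1,\infty[$ has length one, then
\[
\|n\|_{L^\infty(J)}+\|\nu\|_{L^q(J)}\lesssim\inf_Jn.
\]
Consequently, on any interval $J\subset[t_1,\infty[$ of length at least one,
\begin{equation}\label{eq:average}
\int_J\nu_2\,dt\lesssim\int_Jn^2\,dt,\qquad\int_J\nu_3\,dt\lesssim\int_Jn^3\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Let $U=\sum_kG_kQ$, which is bounded in $L^\infty$. By \eqref{eq:conj},
\[
\d_tw-i\Delta w=i\big(F(U+w)-F(U)\big)+i\Big(F(U)-\sum_kF(G_kQ)\Big)+\sum_k\lambda_k^{-2}G_k\cM_kQ.
\]
The first term is $O(|w|+|w|^p)$ pointwise. The second one is negligible in $L^2$. The third one is $O(n+\nu_2)$ in $L^2$, by \eqref{eq:mod1}.

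Let $J'$ be a compact interval of length at most $\tau\le1$, containing $t'$. The quantity $Y=\|n\|_{L^\infty(J')}+\|\nu\|_{L^q(J')}$ is finite, and it depends continuously on the endpoints of $J'$. By \eqref{eq:strich},
\[
Y\lesssim n(t')+\tau Y+Y^2+Y^p.
\]
Fix $\tau$ small. Since $n(t')\lesssim\alpha$, a continuity argument starting from $J'=\{t'\}$ gives $Y\lesssim n(t')$. A bounded number of iterations yields the first claim. Then \eqref{eq:average} follows from H\"older's inequality on unit intervals, since $2<p<q$ and $3<q$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:rigid}}\label{sec:proof}
We write $|a|^2=\sum_ka_k^2$ and $|\beta|^2=\sum_k\beta_k^2$.
\smallbreak

\noindent{\bf Step 1. Monotonicity of the virial.}
For a constant $C_0\ge1$ to be fixed, let
\[
\cV=\sum_k\lambda_k^2Y_k,\qquad Y_k=\kappa\beta_k+\ip{\sB w_k}{w_k}-C_0a_k\beta_k.
\]
The last term serves to control the numbers $a_k$ individually, as \eqref{eq:mass} only determines their sum.

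Fix $k$. By \eqref{eq:m},
\[
\frac d{dt}(\lambda_k^2Y_k)=\d_sY_k+2(\beta_k+m_1)Y_k,\qquad\d_s\beta_k=m_5+\beta_k^2+2\beta_km_1.
\]
Let $\mathcal E=\nu_3+|\beta|\nu_2+n|\beta|^2$. Lemma~\ref{lem:mod} gives
\begin{align*}
\kappa\d_s\beta_k+2\kappa(\beta_k+m_1)\beta_k&=-2a_k-\ip{Ww_k}{w_k}+3\kappa\beta_k^2+O(n|a|+\mathcal E),\\
-\d_s(a_k\beta_k)&=\frac2\kappa a_k^2+O(\mathcal E),\\
(\beta_k+m_1)(Y_k-\kappa\beta_k)&=O(C_0\mathcal E).
\end{align*}
Adding \eqref{eq:mod3}, we find
\[
\frac d{dt}(\lambda_k^2Y_k)=-2a_k+\fq_1(w_k)+3\kappa\beta_k^2+\frac{2C_0}\kappa a_k^2+O(n|a|+C_0\mathcal E).
\]
We now sum over $k$, and use \eqref{eq:mass} and \eqref{eq:coerK}:
\begin{align*}
\cV'\ge{}&KM(Q)-M(u)+cn^2+3\kappa|\beta|^2+\Big(\frac{2C_0}\kappa-C\Big)|a|^2\\
&-Cn|a|-CC_0\mathcal E-Ct^{-20},
\end{align*}
where $c$ and $C$ do not depend on $C_0$. We fix $C_0$ so large that the terms involving $a$ are bounded below by $-cn^2/2$.

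Since $n+|\beta|\lesssim\alpha$, \eqref{eq:average} gives $\int_J\mathcal E\lesssim\alpha\int_J(n^2+|\beta|^2)$ when $|J|\ge1$. Hence, for $\alpha$ small, $t\ge t_1$ and $t'\ge t+1$, with a new constant $c>0$,
\begin{equation}\label{eq:mono}
\cV(t')-\cV(t)\ge\big(KM(Q)-M(u)\big)(t'-t)+c\int_t^{t'}(n^2+|\beta|^2)-Ct^{-19}.
\end{equation}

\noindent{\bf Step 2. A priori decay.}
We have $|\cV|\lesssim n+|\beta|$, so $\cV$ is bounded. Since $M(u)\le KM(Q)$, inequality \eqref{eq:mono} forces
\[
M(u)=KM(Q),\qquad I(t):=\int_t^\infty(n^2+|\beta|^2)\,dt'<\infty.
\]
In particular, $\cV(t')\to0$ along some sequence $t'\to\infty$, and \eqref{eq:mono} becomes
\[
cI(t)\le-\cV(t)+Ct^{-19}.
\]
On the other hand, by \eqref{eq:m} and \eqref{eq:mod1},
\[
\frac\kappa4\,\frac d{dt}\sum_k\lambda_k^4=\kappa\sum_k\lambda_k^2(\beta_k+m_{1,k})=\cV+O(\nu_2+|\beta|^2).
\]
The error term is integrable in view of \eqref{eq:average}, and the scales are bounded. Thus $\int_{t_1}^T\cV$ is bounded uniformly in $T$, and
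\begin{equation}\label{eq:Iint}
\int_{t_1}^\infty I(t)\,dt<\infty.
\end{equation}
This is the estimate \eqref{eq:heur1}. Lemma~\ref{lem:strich} also gives $n(t)^2\lesssim I(t)\to0$.
\smallbreak

\noindent{\bf Step 3. Fast decay of the remainder.}
Let $\tilde a_k=2a_k-\ip{\sS w_k}{w_k}$, which tends to zero. By \eqref{eq:mod4} and \eqref{eq:average},
\[
|\tilde a_k(t)|\lesssim H(t):=\int_t^\infty n^3\,dt',
\]
and so $|a|\lesssim H+n^2$. By \eqref{eq:mass} and \eqref{eq:coerK},
\[
-\sum_k\tilde a_k=\|w\|^2+\sum_k\fq_2(w_k)+O(t^{-20})\ge cn^2-C|a|^2-Ct^{-20}.
\]
Since $H$ and $n$ tend to zero, we obtain $n^2\lesssim H+t^{-20}$ for large $t$. The right hand side is nonincreasing, so $\bar n(t)=\sup_{t'\ge t}n(t')$ satisfies
\begin{equation}\label{eq:nbar}
\bar n(t)^2\lesssim H(t)+t^{-20}.
\end{equation}
We use \eqref{eq:nbar} twice. First, $H\le\bar nI$ gives $\bar n\lesssim I+t^{-10}$, so $\bar n$ is integrable by \eqref{eq:Iint}. Next,
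\[
H(t)\le\bar n(t)^2\int_t^\infty\bar n\,dt'=o\big(\bar n(t)^2\big).
\]
Hence $n(t)\lesssim t^{-10}$.
\smallbreak

\noindent{\bf Step 4. Conclusion.}
Fix $k$ and drop this index. By \eqref{eq:mod1} and Lemma~\ref{lem:strich}, $\int_t^\infty|m|\lesssim t^{-9}$. The definitions \eqref{eq:m} can be rewritten as
\begin{gather*}
\frac d{dt}\frac\beta\lambda=\frac{m_5+\beta m_1}{\lambda^3},\qquad
\dot\lambda=\frac{\beta+m_1}\lambda,\qquad
\dot\xi=\frac{2m_4+\beta m_2}{2\lambda^3},\\
\dot z=2\xi+\frac{m_2}\lambda,\qquad
\dot\theta=\frac{1+m_3}{\lambda^2}+|\xi|^2+\frac{\xi\cdot m_2}\lambda.
\end{gather*}
Thus $\beta/\lambda$ has a limit, which is zero because $\beta\in L^2(t_1,\infty)$. Integrating from infinity, we find successively constants $\lambda_\infty>0$, $\xi_\infty$, $z_\infty$, $\theta_\infty$ such that
\begin{gather*}
\beta=O(t^{-9}),\qquad\lambda=\lambda_\infty+O(t^{-8}),\qquad\xi=\xi_\infty+O(t^{-9}),\\
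z=z_\infty+2\xi_\infty t+O(t^{-8}),\qquad\theta=\theta_\infty+(\lambda_\infty^{-2}+|\xi_\infty|^2)t+O(t^{-7}).
\end{gather*}
Therefore
\begin{equation}\label{eq:GkRk}
\|G_k(t)Q-R_k(t)\|=O(t^{-7}),
\end{equation}
for a solitary wave $R_k$ with velocity $2\xi_\infty$. If two of these velocities were equal, the corresponding difference $z_j-z_k$ would be bounded, contrary to our assumption. Together with Step~3, this proves \eqref{eq:rate}, and hence Theorem~\ref{theo:rigid}.

\section{Uniqueness of multi-solitons}\label{sec:unique}

We now prove Theorem~\ref{theo:unique}. Let $u$ and $\tilde u$ be two solutions satisfying \eqref{eq:multi}, and set $R=\sum_kR_k$. We write $R_k(t)=G_k(t)Q$, where $G_k$ now has the explicit parameters of $R_k$. For these parameters, $\beta_k=0$ and $\cM_k=0$. Constants may depend on $u$ and $\tilde u$, and $t$ is large.
\smallbreak

\noindent{\bf Step 1. Rate of convergence.}
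Letting $t\to\infty$ in \eqref{eq:multi}, we get $M(u)=KM(Q)$. Theorem~\ref{theo:rigid} thus applies on some interval $[t_0,\infty[$, and gives \eqref{eq:rate} with certain solitary waves $R_k'$.

By the last assertion of Lemma~\ref{lem:decomp} and by \eqref{eq:GkRk}, $\|R_k(t)-R_k'(t)\|\to0$. Comparing the moduli, we see that $R_k$ and $R_k'$ have the same scale, velocity and position. They then differ by a constant phase factor, which must be one. The same holds for $\tilde u$. Hence
\[
\|u(t)-R(t)\|+\|\tilde u(t)-R(t)\|\lesssim t^{-7}.
\]
Let $J_t=[t,t+1]$ and $r=|u-R|+|\tilde u-R|$. The argument of Lemma~\ref{lem:strich}, with $\cM_k=0$, yields
\begin{equation}\label{eq:rS}
\|r\|_{S(J_t)}\lesssim t^{-7}.
\end{equation}

\noindent{\bf Step 2. Equation for the difference.}
Let
\[
\zeta=u-\tilde u,\qquad\zeta_k=G_k^{-1}\zeta,\qquad Z(t)=\sup_{t'\ge t}\|\zeta(t')\|\lesssim t^{-7}.
\]
We have $|F(u)-F(\tilde u)|\lesssim(1+r^{p-1})|\zeta|$. By \eqref{eq:strich} and \eqref{eq:rS}, this gives $\|\zeta\|_{S(J_t)}\lesssim Z(t)$. Write
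\[
\d_t\zeta=i\Delta\zeta+i\sum_kF'(R_k)\zeta+i\Phi,
\]
where $F'$ is the real differential of $F$. Since $p>2$, $F'$ is locally Lipschitz, and $F'(R)-\sum_kF'(R_k)$ is exponentially small in $L^\infty$. Thus
\[
|\Phi|\lesssim(t^{-7}+r+r^{p-1})|\zeta|.
\]
The norm of $S(J_t)$ controls those of $L^2$, $L^3$ and $L^q$ on $J_t\times\R^d$. By H\"older's inequality,
\begin{equation}\label{eq:Phi}
\int_{J_t}\int_{\R^d}|\Phi|\,|g|\lesssim t^{-7}Z(t)\,\|g\|_{S(J_t)}.
\end{equation}
In the frame of the $k$-th soliton, the equation becomes
\begin{equation}\label{eq:zetak}
\d_t\zeta_k=\lambda_k^{-2}A\zeta_k+iG_k^{-1}\Big(\Phi+\sum_{j\ne k}F'(R_j)\zeta\Big).
\end{equation}
For $j\ne k$, we have $\|G_k^{-1}F'(R_j)\zeta\|_{\loc}\lesssim e^{-\delta t}\|\zeta\|$ for some $\delta>0$.
\smallbreak

\noindent{\bf Step 3. Almost conserved quantities.}
Let
\[
\mathcal N=\|\zeta\|^2+\sum_k\ip{\sS\zeta_k}{\zeta_k}.
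\]
On the one hand,
\[
\frac d{dt}\|\zeta\|^2=2\sum_k\lambda_k^{-2}\ip{iV\zeta_k}{\zeta_k}+2\ip{i\Phi}\zeta.
\]
On the other hand, by \eqref{eq:zetak}, Lemma~\ref{lem:chain} and Proposition~\ref{prop:S},
\[
\frac d{dt}\ip{\sS\zeta_k}{\zeta_k}=-2\lambda_k^{-2}\ip{iV\zeta_k}{\zeta_k}+2\ip{i\Phi}{G_k\sS\zeta_k}+O(e^{-\delta t}\|\zeta\|^2).
\]
The terms containing $V$ cancel in the sum. Since $\|G_k\sS\zeta_k\|_{S(J_t)}\lesssim Z(t)$, estimate \eqref{eq:Phi} gives $\int_{J_t}|\mathcal N'|\lesssim t^{-7}Z(t)^2$. As $\mathcal N$ tends to zero,
\begin{equation}\label{eq:Nsmall}
|\mathcal N(t)|\lesssim t^{-6}Z(t)^2.
\end{equation}
Similarly, \eqref{eq:zetak}, \eqref{eq:nilp} and \eqref{eq:Phi} give
\[
\frac d{dt}\ell(\zeta_k)=\lambda_k^{-2}\mathsf n\,\ell(\zeta_k)+\epsilon_k,\qquad\int_{J_t}|\epsilon_k|\lesssim t^{-7}Z(t).
\]
We have $|e^{\tau\mathsf n}|\lesssim1+|\tau|^3$ and $\ell(\zeta_k)=O(t^{-7})$. We may therefore use Duhamel's formula from infinity, which yields
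\begin{equation}\label{eq:lsmall}
|\ell(\zeta_k(t))|\lesssim\int_t^\infty(t')^3|\epsilon_k(t')|\,dt'\lesssim t^{-3}Z(t).
\end{equation}

\noindent{\bf Conclusion.}
By Lemma~\ref{lem:sum}, \eqref{eq:Nsmall} and \eqref{eq:lsmall},
\[
\|\zeta(t)\|^2\lesssim\mathcal N(t)+C\sum_k|\ell(\zeta_k(t))|^2\lesssim t^{-6}Z(t)^2.
\]
Taking the supremum over later times gives $Z(t)\lesssim t^{-3}Z(t)$, so $Z(t)=0$ for large $t$. By Proposition~\ref{prop:LWP}, $u=\tilde u$ on their common interval of definition. This proves Theorem~\ref{theo:unique}.

\end{document}
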